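\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\Ito}{\mathbf N}
\newcommand{\K}{\mathcal K}
\newcommand{\Co}{\mathcal C}
\newcommand{\tr}{\mathbf t}
\newcommand{\hgt}{\operatorname{ht}}
\numberwithin{equation}{section}

\begin{document}

\title{The scaling limit of the Radial Spanning Tree\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \emph{Radial Spanning Tree} (RST) joins each point of a Poisson process in $\R^d$ to its nearest neighbor among the points closer to the origin. Garcia-Sanchez recently proved that it is \emph{straight} in all dimensions: its distant sub-trees lie in thin cones. We determine the scaling limit of these sub-trees for every $d\geq3$. A typical infinite sub-tree rooted at distance $r$ converges, together with its embedding and its ends, to a \emph{Brownian continuum random tree} cut at height one and carrying Gaussian labels. The convergence holds in the Gromov--Hausdorff sense, and the points at height one are the limits of the infinite branches. For $d=3$ the limit is the standard Brownian snake, and the set of asymptotic directions of the sub-tree converges to the support of a planar \emph{super-Brownian} cluster. We obtain along the way a law of large numbers for the number of infinite sub-trees. We also prove that the deep sub-trees of the \emph{Directed Spanning Forest} converge to the Brownian snake for $d\geq3$, which is the higher-dimensional counterpart of the convergence of the planar forest to the Brownian web.
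\end{abstract}

\section{Introduction}

Fix $d\geq3$, write $m\coloneqq d-1$, and let $\N$ be a Poisson point process of unit intensity in $\R^d$. For $x\neq0$, let $\hat x\coloneqq x/\|x\|$, and let $\Psi(x)$ be the point nearest to $x$ among the points of $\N\cup\{0\}$ in the open ball $B(0,\|x\|)$. The edges $(x,\Psi(x))$, $x\in\N$, form a tree rooted at $0$, the \emph{Radial Spanning Tree} (RST). The \emph{sub-tree} $T_v$ of a vertex $v$ consists of the vertices whose path to the root passes through $v$. Our starting point is the following result.

\begin{Proposition}[Theorem 1.2 in \cite{GS}]
\label{prop_straight}
Almost surely, all degrees in the RST are finite, and the RST is straight: the diameter of $\{\hat x:x\in T_v\}$ tends to $0$ as $\|v\|\to\infty$. Every infinite branch has an asymptotic direction, and every direction is attained.
\end{Proposition}

Thus, for each $r>0$, the sphere at infinity is shared among the infinite sub-trees that start at distance $r$. Their roots form the set
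\[V_r^\infty\coloneqq\{v\in V_r:T_v\text{ is infinite}\},\qquad\text{where}\quad V_r\coloneqq\{v\in\N:\|v\|>r\geq\|\Psi(v)\|\},\]
and we write $\chi_r\coloneqq\#V_r^\infty$. \emph{What does one of these sub-trees look like? How do its infinite branches split? Which set of directions does it reach?} We answer these questions by a scaling limit.

A \emph{labeled tree} will mean a compact rooted metric space with a continuous map to $\R^d$, called the label, and a closed set of \emph{marked} points. The distance between two labeled trees is the infimum, capped at $1$, of those $\varepsilon$ for which some correspondence between them has the following properties. It matches the roots, it changes distances and labels by at most $\varepsilon$, and it matches every marked point of either tree with at least one marked point of the other. Without marks, this gives the usual Gromov--Hausdorff topology for spatial trees \cite{DLG}.

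For $v\in V_r^\infty$, let $\tr_v$ be the set $T_v$ completed by one marked point for each infinite branch through $v$. Its root is $v$. Its metric and labels are
\[\hgt(x)+\hgt(y)-2\hgt(x\wedge y)\quad\text{and}\quad\frac{\sqrt r}{\sigma}(\hat x-\hat v),\qquad\text{where}\quad\hgt(x)\coloneqq1-\Big(\frac r{\|x\|}\Big)^{d-2}.\]
Here $x\wedge y$ is the most recent common ancestor, and $\sigma>0$ is the diffusion constant defined in \eqref{eq_sigma}. For an infinite branch $x$ we set $\hgt(x)=1$, and $\hat x$ is its asymptotic direction. We rotate the labels so that $\hat v=-e_d$.

To describe the limit, let $\Ito$ be the It\^o measure of positive Brownian excursions, normalized by $\Ito(\text{height}>a)=1/a$. An excursion codes a real tree, the \emph{Brownian continuum random tree} \cite{Aldous,LeGall}. Given a H\"older continuous increasing function $q$ with $q(0)=0$, \emph{labels with clock $q$} are the continuous centered Gaussian field on this tree with values in $\R^m\times\{0\}$, independent coordinates, and covariance $q(\hgt(x\wedge y))$. Let $\tr^{(d)}$ be obtained by conditioning the height to exceed $1$, removing all points above height $1$, marking the points at height $1$, and using the clock
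\[q(a)=1-(1-a)^{1/(d-2)}.\]

\begin{Theorem}
\label{thm_main}
For each $d\geq4$ there is a constant $\gamma=\gamma(d)>0$ such that the following holds. Set
\[N_r\coloneqq\frac{2}{\sigma^2}\,r\log r\quad\text{if }d=3,\qquad N_r\coloneqq\frac{2(d-2)}\gamma\,r^{d-2}\quad\text{if }d\geq4.\]
For every $d\geq3$ and every bounded Lipschitz function $F$ of labeled trees,
\[\frac1{N_r}\sum_{v\in V_r^\infty}F(\tr_v)\xrightarrow[r\to\infty]{}\E[F(\tr^{(d)})]\qquad\text{in }L^1.\]
In particular, $\chi_r/N_r\to1$ in $L^1$. If $v$ is uniform in $V_r^\infty$, then $\tr_v$ converges in law to $\tr^{(d)}$, and its rescaled set of asymptotic directions converges in law, for the Hausdorff distance, to the set of labels at height $1$.
\end{Theorem}

For $d=3$ the clock is $q(a)=a$, so the limit is the standard Brownian snake. The limiting set of directions is then the support at time $1$ of a planar super-Brownian cluster conditioned to survive \cite[Chapter IV]{LeGall}. This set has Hausdorff dimension $2$ and zero area \cite{LGP}. In every dimension, the ancestral lines of height $1$ in the Brownian tree split at rate $1/(1-a)$ at height $a$. In the time variable $s=1-r/\|x\|$, the limiting infinite branches therefore form a binary branching Brownian motion in $\R^{d-1}$ with branching rate $(d-2)/(1-s)$.

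The \emph{Directed Spanning Forest} (DSF) joins each $x\in\N$ to the nearest point of $\N$ with a larger last coordinate. It is the local limit of the RST far from the origin. Call $-x\cdot e_d$ the \emph{depth} of $x$. Let $V^{(n)}$ be the set of $v\in\N\cap([0,1]^m\times\R)$ whose outgoing edge crosses depth $0$ and whose sub-tree contains a vertex of depth larger than $n$. Let $\tr_v^{(n)}$ be this sub-tree, with height equal to depth divided by $n$, labels equal to the first $m$ coordinates of $(x-v)/(\sigma\sqrt n)$, and no marks.

\begin{Theorem}
\label{thm_dsf}
For $d\geq3$, all sub-trees of the DSF are almost surely finite, and
\[\E\#V^{(n)}\sim\frac{\log n}{2\pi\sigma^2n}\quad\text{if }d=3,\qquad\E\#V^{(n)}\sim\frac2{\gamma|\mathbb S^{d-1}|\,n}\quad\text{if }d\geq4.\]
The Palm law $\E[\sum_{v\in V^{(n)}}\delta_{\tr_v^{(n)}}]/\E\#V^{(n)}$ converges weakly to the law of the Brownian tree under $\Ito(\,\cdot\mid\textnormal{height}>1)$, with labels of clock $q(a)=a$.
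\end{Theorem}

We now discuss earlier work. Baccelli and Bordenave \cite{BB} introduced both models and proved that the planar RST is straight, in the sense of Howard and Newman \cite{HN}. In the plane, $\E\chi_r=o(r)$ was shown by Baccelli, Coupier and Tran \cite{BCT}; see also \cite{Coupier}. Coupier, Saha, Sarkar and Tran \cite{CSST} proved the conjecture of \cite{BB} that the planar DSF converges to the Brownian web. Beyond the plane, Garcia-Sanchez proved Proposition~\ref{prop_straight}, and showed in \cite{GSdsf} that the DSF is a single tree for $d=3$ and has infinitely many trees for $d\geq4$. These works do not give a scaling limit for $d\geq3$.

Our guide is the theory of coalescing random walks on $\mathbb Z^m$ and of their dual, the voter model. There, Sawyer \cite{Sawyer} computed the moments of the cluster size, Bramson and Griffeath \cite{BG} deduced the survival probability, and Bramson, Cox and Le Gall \cite{BCL} obtained the super-Brownian limit of clusters and of their supports. We follow the same route from moments to survival and then to sets. General versions of the last two steps appear in \cite{HH,HP}, and the passage from sampled sub-trees to the whole tree is due to Aldous \cite{Aldous}.

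The inputs of that theory are missing for the RST. Its paths are not Markov, their law changes with the distance to the origin, and two paths influence each other before they meet. Moreover, for $d\geq3$, paths at diffusive distance merge with a probability tending to $0$. The tree structure is carried by rare events, which an invariance principle does not see.

We deal with this by starting the paths in independent uniform directions. Two groups of paths that have not yet interacted can then be rotated separately. However rare the history of each group, their relative position is uniform, and the next merger is a problem about two paths. No local limit theorem or correlation inequality is needed. To restart paths we use renewal events modeled on those of \cite{CSST,GSdsf,GS}, whose frequency we control by a short percolation argument. As in \cite{GSdsf}, the distance between two paths is studied with Lyapunov functions.

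\subsection*{Structure of the paper}

Section~\ref{sec_exploration} introduces the exploration of paths and states the key estimate, Theorem~\ref{thm_key}, on the event that $k$ paths all merge. Section~\ref{sec_renewal} constructs the renewal decomposition. Section~\ref{sec_trees} derives Theorems~\ref{thm_main} and~\ref{thm_dsf} from the key estimate. Section~\ref{sec_two} treats two paths, and Section~\ref{sec_key} proves Theorem~\ref{thm_key}. The last two sections do not use Section~\ref{sec_trees}.

\section{The exploration process}
\label{sec_exploration}

We call $\|x\|$ the \emph{level} of $x$, and say that $x$ is \emph{above} $t$ if $\|x\|>t$. The \emph{path} from $x\neq0$ is $x_0=x$, $x_{i+1}=\Psi(x_i)$. The starting point need not belong to $\N$. Write $B^0(x,\ell)\coloneqq B(x,\ell)\cap B(0,\|x\|)$. The \emph{lens} of $x_i$ is the closure of $B^0(x_i,\|x_{i+1}-x_i\|)$, and its interior contains no point of $\N$. A lens of radius $\ell$ at $x$ contains the ball $B(x-\ell\hat x/2,\ell/2)$. Hence, as in \cite[Lemma 2.3]{GS},
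\begin{equation}
\label{eq_edge}
\P(\|\Psi(x)-x\|>\ell)\leq e^{-c\ell^d}.
\end{equation}
The constants $c,C>0$ may change from line to line. They may depend on $d$, on the parameters $T$ and $k$ below, and on the order of a moment.

Let $X(t)$ be the first point of the path with level at most $t$, and $\hat X(t)$ its direction. The \emph{history set} $H_t$ is the union of the lenses of the points of the path above $t$. Let $H_t^+$ be its closed $4\kappa$-neighborhood, where $\kappa=\kappa(d)$ is fixed in Lemma~\ref{lem_perco}. For a family of paths we take unions. The \emph{record} of the family at level $t$ consists of the paths up to $X(t)$ and of $\N\cap H_t^+$.

Two paths or families \emph{touch above $t$} if their sets $H_t^+$ intersect. The \emph{coalescence level} of two paths is the level of their first common vertex.

\begin{Lemma}
\label{lem_factor}
Fix $t$ and the starting points of several families of paths. On the event that no two families touch above $t$, the joint law of their records at level $t$ is the same as if they were built on independent copies of $\N$.
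\end{Lemma}

\begin{proof}
Cover each set $H_t^+$ by the closed dyadic cubes of a given mesh that meet it. The event that this cover equals a given set $A$, and the record on this event, depend only on $\N\cap A$. Disjoint sets $A$ therefore give independent contributions. Sum over disjoint covers and let the mesh tend to $0$.
\end{proof}

The same discretization gives the resampling property (compare \cite[Proposition 2.1]{GS}). Given $\N\setminus B(0,t)$ and the paths up to $X(t)$, the restriction of $\N$ to $B(0,t)\setminus H_t$ is Poisson.

\medskip
We study the tree between levels $r$ and $r+Tn$, where $T$ is fixed and
\begin{equation}
\label{eq_regime}
n\to\infty,\qquad r\geq n,\qquad n/r\to\lambda\in[0,1].
\end{equation}
Limits are taken along arbitrary sequences satisfying \eqref{eq_regime}. By extracting subsequences, the resulting estimates are uniform in $r\geq n$. The level $r+nt$ is said to have \emph{rescaled level} $t$. Set
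\[h(t)\coloneqq\int_0^t\frac{du}{(1+\lambda u)^m},\qquad g(t)\coloneqq\int_0^t\frac{du}{(1+\lambda u)^2},\qquad
\theta=\theta(n,r)\coloneqq\begin{cases}\sigma^2nr^{-2}/\log n&\text{if }d=3,\\ \gamma nr^{-m}&\text{if }d\geq4.\end{cases}\]
The measure $\theta\,dh$ will be the rate at which two uniform paths merge, and $g$ will be the variance of the labels.

Consider paths $X_1,\dots,X_k$ started in independent uniform directions, at rescaled levels $t_1,\dots,t_k\in[0,T]$. Let $\Co$ be the event that they all pass through a common point of $\N$ above $r$. Let $\K\supset\Co$ be the event that touching above $r$ defines a connected graph on $\{1,\dots,k\}$. On $\Co$, the \emph{configuration} of the paths consists of the direction $\xi\coloneqq\hat X_1(r)$, the rescaled coalescence levels $b_{ij}$, with $b_{ii}=t_i$, and the labels
\[w_i(t)\coloneqq\frac r{\sigma\sqrt n}\big(\hat X_i(r+nt)-\xi\big),\qquad t\in[0,T].\]
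We use the Skorokhod topology for the $w_i$. All their limits will be continuous.

Define a finite measure $Q_{t_1,\dots,t_k}$ on configurations as follows. Sum over the unordered binary trees with a root of degree one at level $0$ and leaves $1,\dots,k$ at levels $t_1,\dots,t_k$. Integrate the levels of the $k-1$ branch points against $dh$, subject to levels increasing away from the root. This defines the $b_{ij}$. Take $\xi$ uniform on the sphere. Finally, let the $w_i$ be centered Gaussian processes in $\xi^\perp$, with independent coordinates and covariance $g(t\wedge t'\wedge b_{ij})$ between $w_i(t)$ and $w_j(t')$.

\begin{Theorem}
\label{thm_key}
For a suitable choice of $\gamma>0$ when $d\geq4$, the following holds for all $k\geq1$ and $T>0$.
\begin{itemize}
\item[\textnormal{(i)}] For large $n$, we have $\P(\K)\leq C\theta^{k-1}$, uniformly in the starting levels.
\item[\textnormal{(ii)}] If the rescaled starting levels converge to $t_1,\dots,t_k\in(0,T]$, then $\theta^{1-k}$ times the law of the configuration on $\Co$ converges weakly to $Q_{t_1,\dots,t_k}$.
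\item[\textnormal{(iii)}] Let $n=r$ and $T\geq8$. Two paths started in independent uniform directions, at any levels at least $Tr$, coalesce above $r$ with probability $\theta\,(h(\infty)+O(1/T)+o(1))$. This is uniform in the starting levels, and the constant in $O(1/T)$ depends only on $d$.
\end{itemize}
\end{Theorem}

\section{Renewal decomposition}
\label{sec_renewal}

\subsection{Good levels}

Let $\mathbb G\coloneqq\{20\kappa j:j\geq1\}$. For the path from $x$, a level $s\in\mathbb G$ with $s+\kappa<\|x\|$ is \emph{good} if $H_{s+\kappa}$ lies above $s$, and \emph{bad} otherwise.

\begin{Lemma}
\label{lem_perco}
There is $C_0$ such that, for all $1\leq\ell\leq\|x\|$ and $u\geq C_0\ell$,
\[\P(H_{\|x\|-\ell}\text{ meets more than $u$ unit lattice cubes})\leq Ce^{-cu}.\]
Moreover, $\kappa\geq d$ can be fixed so that $[\|x\|-\ell,\|x\|]$ contains more than $\ell/(2000\kappa)$ bad levels with probability at most $Ce^{-c\ell}$.
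\end{Lemma}

\begin{proof}
A lens is convex. Shrinking it toward one of its points gives the following fact: if a lens has radius larger than $a$, then the $2a$-neighborhood of each of its points contains a ball of radius $a/2$ free of $\N$.

Tile $\R^d$ by cubes of side $a$. Call a cube \emph{regular} if its $2a$-neighborhood contains no such empty ball, and no two points of $\N$ whose levels differ by less than $\eta$. The range of dependence, counted in cubes, does not depend on $a$. Taking $a$ large and then $\eta$ small makes the probability of regularity uniformly as close to $1$ as we wish. By the Peierls argument, with probability at least $1-Ce^{-cj}$, more than half of the cubes are regular in every connected set of $j$ cubes that contains $x$.

A regular cube can only meet lenses of radius at most $a$. The edge of such a lens lowers the level by at least $\eta$, unless it starts at $x$ or ends at $0$. Levels decrease along the path, so the connected set $H_{\|x\|-\ell}$ meets at most $4^d(\ell/\eta+3)$ regular cubes. This proves the first claim.

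If $s$ is bad, a lens of radius larger than $\kappa$ has a point at level $s$. The $2\kappa$-neighborhood of the unit cube containing this point then contains an empty ball of radius $\kappa/2$. For a given cube this has probability at most $Ce^{-c\kappa^d}$, and these events are independent for distinct levels of $\mathbb G$. There are at most $e^{C_1\ell}$ ways to choose a connected set of at most $C_0\ell$ unit cubes containing $x$, together with a subset of it. The probability in the second claim is therefore at most
\[Ce^{-c\ell}+e^{C_1\ell}\big(Ce^{-c\kappa^d}\big)^{\ell/(2000\kappa)},\]
with constants independent of $\kappa$. Take $\kappa$ large.
\end{proof}

\subsection{Construction}

For $z$ at a level of $\mathbb G$, let
\[E(z)\coloneqq\{\#(\N\cap B^0(z,3\kappa))=\#(\N\cap B^0(z,1))=1\},\qquad\P_z\coloneqq\P(\,\cdot\mid E(z)).\]
We have $\P(E(z))\geq c$, so $\P_z\leq C\,\P$.

Let $s$ be a good level. Put $x^*\coloneqq X(s+\kappa)$, and let $z$ be its radial projection on level $s$. Call $s$ a \emph{pre-renewal} if $B(z,3\kappa)$ contains no point of $\N$ with level in $[s,\|x^*\|)$. Call it a \emph{renewal}, with \emph{restart point} $z$, if in addition $E(z)$ occurs. In that case $\Psi(x^*)=\Psi(z)$, since the point of $B^0(z,1)$ is at distance less than $2\kappa$ from $x^*$ and all other candidates are at distance at least $2\kappa$. Below $s$, the original path and the path from $z$ have the same vertices, good levels and renewals.

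The pre-renewal event at $s$ is determined by $\N\setminus B(0,s)$. On this event, so are the path up to $x^*$ and all higher renewals. On the other hand, $E(z)$ concerns only $\N\cap B(0,s)$. This gives the \emph{Markov property}: given $\N\setminus B(0,s)$ and a renewal at $s$, the configuration in $B(0,s)$ has law $\P_z$.

The same holds for two or three paths on $\N$ that renew at $s$ with restart points more than $6\kappa$ apart. We call such a common renewal \emph{separated}. The events $E(z)$ are then independent, and we write $\P_{z,z'}\coloneqq\P(\,\cdot\mid E(z)\cap E(z'))\leq C\,\P$. A common renewal at $s$ is separated whenever the paths do not touch above $s+\kappa$. Note also that a renewal at $s$ can be read from the record at level $s+\kappa$.

\begin{Lemma}
\label{lem_renewal}
Let $1\leq\ell\leq t$. Each of the following statements holds with probability at least $1-Ce^{-c\ell}$.
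\begin{itemize}
\item[\textnormal{(a)}] One, two or three paths, built on independent copies of $\N$ from any points of level at least $t$, have at least $c\ell$ common renewals in $[t-\ell,t]$.
\item[\textnormal{(b)}] Two paths built on $\N$ from points of level $t$ coalesce above $t-\ell$, or have a separated renewal in $[t-\ell,t]$.
\end{itemize}
\end{Lemma}

\begin{proof}
We may take $\ell$ large. Suppose first that the starting levels are at most $t+\ell$. By Lemma~\ref{lem_perco}, outside an event of probability $Ce^{-c\ell}$, at least half of the levels in $\mathbb G\cap[t-\ell,t]$ are good for all the paths. At each such level $s$, apply the resampling property at $s+\kappa$.

In (a), a common renewal has conditional probability at least $c$. The same is true in (b) if the two projections are more than $6\kappa$ apart. Otherwise the two current vertices are within distance $8\kappa$. With probability at least $c$ there is then no unexplored point within distance $8\kappa$ of the higher one, and the paths coalesce. The outcome of each trial is known before the next one begins. The claims follow by comparison with a binomial variable.

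In particular, the gaps between the renewals of one path have uniformly exponential tails. Now let a path start above $t+\ell$. Summing over the possible levels of its last renewal above $t+\ell$, or its starting level, shows that it has no renewal in $[t,t+\ell]$ with probability at most $Ce^{-c\ell}$. Apply Lemma~\ref{lem_perco} from each renewal in that interval. This gives the same bound on the number of bad levels, and we conclude as before.
\end{proof}

\subsection{A single path}
\label{sec_single}

A \emph{step} goes from a starting or restart point $z$, at level $s$, to the next restart point $z_1$, at level $s_1$. Its \emph{depth} is $s-s_1$, and its \emph{size} is
\[D\coloneqq10\kappa+\sup\{\|y-z\|:y\in H_{s_1+\kappa}\},\]
where $H$ refers to the path from $z$. If there is no further renewal, the step is the whole remaining path, and we set $s_1=0$ and $\hat z_1=\hat z$. By Lemmas~\ref{lem_perco} and~\ref{lem_renewal}, sizes have uniformly exponential tails.

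The \emph{piece} of the step is the $4\kappa$-neighborhood of the lenses of the original path from $X(s+\kappa)$ up to, but excluding, $X(s_1+\kappa)$. It lies within distance $D$ of $z$, and between levels $s_1-4\kappa$ and $s+5\kappa$.

By invariance under the orthogonal maps fixing $z$,
\begin{equation}
\label{eq_iso}
\hat z_1=\hat z\cos\alpha+U\sin\alpha,\qquad0\leq\alpha\leq CD/s,
\end{equation}
where $U$ is a uniform unit vector of $z^\perp$, independent of $(\alpha,s_1,D)$.

Keep $z$ and $\N$ fixed, and let the center of the spheres recede to infinity in direction $e_d$. The definitions above become their analogues for the DSF, with depth in place of level, and the two previous lemmas hold there with the same proofs. Finitely many steps of the DSF involve finitely many comparisons of distances and levels, all almost surely strict. Hence any fixed number of steps converge in law as $s\to\infty$, and so do their moments. We call this the \emph{flat limit}. Let $\mu_1$ be the mean depth of a step in the flat limit and $Y\in\R^m$ its lateral displacement, which is almost surely nonzero. We define
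\begin{equation}
\label{eq_sigma}
\sigma^2\coloneqq\frac{\E\|Y\|^2}{m\mu_1}\in(0,\infty).
\end{equation}

\begin{Proposition}
\label{prop_single}
Consider the path from a point $x$ of fixed level and uniform direction, under $\P$, or under $\P_x$ if $\|x\|\in\mathbb G$.
\begin{itemize}
\item[\textnormal{(a)}] Theorem~\ref{thm_key}\textnormal{(ii)} holds for $k=1$.
\item[\textnormal{(b)}] If $p\geq2$ and $1\leq\ell\leq\|x\|/2$, then $\E\sup_{\|x\|-\ell\leq t\leq\|x\|}\|\hat X(t)-\hat x\|^p\leq C\ell^{p/2}\|x\|^{-p}$.
\item[\textnormal{(c)}] If $L\geq1$, then $H_0^+$ meets a given ball $B(y,L)$ with probability at most $CL^d\|y\|^{-m}$.
\end{itemize}
\end{Proposition}

\begin{proof}
By \eqref{eq_iso}, an increment of the direction is a martingale increment of size $O(D/s)$ plus a term of size $O(D^2/s^2)$. At most $\ell+1$ steps start in an interval of length $\ell$, and within a step the direction moves by $O(D/s)$. Burkholder's inequality gives (b).

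The martingale increment has covariance $(\sigma^2\mu_1+o(1))s^{-2}$ times the projection on $z^\perp$. The mean depth is $\mu_1+o(1)$, and by (b) the direction stays within $o(1)$ of $\hat x$. The law of large numbers for the depths and the martingale invariance principle give (a).

For (c), sum over the level $s$ at which a step starts. The direction of its starting point is uniform and independent of its size. The probability is thus at most
\[C\|y\|^{-m}\sum_{s\in\mathbb G\cup\{\|x\|\}}\E\big[(D+L)^m;\ D+L\geq|s-\|y\||\big]\leq CL^d\|y\|^{-m}.\qedhere\]
\end{proof}

Since $r$ may be far larger than $n$, we record why events of very small probability can still be discarded.

\begin{Lemma}
\label{lem_negligible}
In the setting of Theorem~\ref{thm_key}\textnormal{(i)}, suppose that an event $B$ has conditional probability at most $Ce^{-n^c}$ given the starting points. Then $\P(B\cap\K)\leq Ce^{-n^c/3}r^{-m(k-1)}$. This applies to the event that one of the paths has an edge longer than $n^{1/4}$ starting above $r$.
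\end{Lemma}

\begin{proof}
If the set of starting points has diameter $u\geq Cn$, then $\K$ has conditional probability at most $Ce^{-cu}$ by Lemma~\ref{lem_perco}. Apply the Cauchy--Schwarz inequality given the starting points, and integrate. This yields the bound $Ce^{-n^c/2}(n/r)^{m(k-1)}$. The last claim follows from the exponential tails of the sizes of the $O(n)$ steps.
\end{proof}

\section{From paths to trees}
\label{sec_trees}

In this section we assume Theorem~\ref{thm_key}. We say that $v$ \emph{reaches} $R$ if $T_v$ has a vertex above $R$, and we let $\chi(r,R)$ be the number of $v\in V_r$ that reach $R$. It is non-decreasing in $r\leq R$. By \eqref{eq_edge} and the Mecke equation, $\E\#V_r\leq Cr^m$ for $r\geq1$.

\subsection{Surviving sub-trees}

Our first lemma transfers estimates from a path with a fixed starting point to the paths that come from far above.

\begin{Lemma}
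\label{lem_transfer}
Let $1\leq\ell\leq u$, and let $\mathcal P$ be a property of a point and of $\N\cap B(0,u)$. Suppose that, for the path from any fixed point with level in $[u,u+\ell/2]$, the point $X(u)$ has property $\mathcal P$ with probability at most $\beta$. Then
\[\E\#\{v\in V_u:v\text{ reaches }u+\ell,\ \Psi(v)\text{ has }\mathcal P\}\leq C\beta\,\E\chi(u+\ell/2,u+\ell)+Cu^me^{-c\ell}.\]
\end{Lemma}

\begin{proof}
We may take $\ell$ large. Each $v$ counted lies on the path from a vertex of $V_{u+\ell}$. By the Mecke equation, \eqref{eq_edge} and Lemma~\ref{lem_renewal}, the mean number of such vertices whose path has fewer than $c\ell$ renewals in $I\coloneqq[u+2,u+\ell/2]$ is at most $Cu^me^{-c\ell}$.

For $s\in\mathbb G\cap I$, let $\mathcal Z_s$ be the set of projections $z$ given by pre-renewals at $s$ of paths from vertices above $u+\ell$. It is independent of $\N\cap B(0,s)$. Distinct points $z\in\mathcal Z_s$ satisfying $E(z)$ come from distinct vertices of $V_s$ that reach $u+\ell$. Hence
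\[\E\#\mathcal Z_s\leq C\,\E\chi(s,u+\ell)\leq C\,\E\chi(u+\ell/2,u+\ell).\]
The mean number of $z\in\mathcal Z_s$ whose path leads to a point with property $\mathcal P$ is at most $\beta\,\E\#\mathcal Z_s$. Each remaining $v$ gives such a point for at least $c\ell$ values of $s$, and $z$ determines $v$. Sum over $s$ and divide by $c\ell$.
\end{proof}

For $v\in V_r$, let the \emph{mass} $M_v(R)$ be the normalized measure of the set of directions $\zeta$ such that the path from $R\zeta$ passes through $v$.

\begin{Proposition}
\label{prop_count}
We have $\E\chi(r,r+n)\leq C/\theta(n,r)$ for all $r\geq n\geq2$. Moreover, for $\varepsilon>0$ and $0<t<T$,
\begin{align}
\theta\,\E\#\{v\in V_r:M_v(r+nt)>\varepsilon\theta\}&\to\frac2{h(t)}e^{-2\varepsilon/h(t)},\label{eq_heavy}\\
\limsup\ \theta\,\E\#\{v\in V_r:v\text{ reaches }r+nT,\ M_v(r+nt)\leq\varepsilon\theta\}&\leq C_t\,\varepsilon^2,\label{eq_light}\\
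\theta\,\E\chi(r,r+nT)&\to\frac2{h(T)}.\label{eq_count}
\end{align}
The bound \eqref{eq_light} is locally uniform in $t\in(0,T)$.
\end{Proposition}

\begin{proof}
Start a path in a uniform direction at a rescaled level $t'\in[t,T]$. Let $M^*$ be the mass at level $r+nt$ of the vertex of $V_r$ on this path, with $M^*=0$ if there is none. Then $\E[(M^*)^{k-1}]$ is the probability of $\Co$ for this path and $k-1$ others started at rescaled level $t$. There are $k!(k-1)!/2^{k-1}$ ways to merge $k$ labeled objects by successive binary mergers. Theorem~\ref{thm_key}(ii) therefore gives
\[\E[(M^*/\theta)^{k-1}]\to k!\,(h(t)/2)^{k-1}.\]
Thus $2M^*/(\theta h(t))$ converges in law to the density $xe^{-x}$, uniformly in $t'$. For $t'=t$, the expected count in \eqref{eq_heavy} equals $\E[1/M^*;M^*>\varepsilon\theta]$, and \eqref{eq_heavy} follows.

Apply Lemma~\ref{lem_transfer} with $u=r+nt$ and $\ell=n\min(T-t,1)$. Let $\mathcal P$ say that the path from the point contains no $v\in V_r$ with $M_v(u)>\varepsilon\theta$. By isotropy and the previous paragraph, the expected count in \eqref{eq_light} is at most
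\begin{equation}
\label{eq_recursion}
(C_t\varepsilon^2+o(1))\,\E\chi(u+\ell/2,u+\ell)+o(1/\theta).
\end{equation}
Take $T=1$, $t=1/2$ and $\varepsilon$ small. Writing $f(n,r)\coloneqq\theta(n,r)\E\chi(r,r+n)$, we obtain from \eqref{eq_heavy} and \eqref{eq_recursion} that
\[f(n,r)\leq C+\tfrac12f(n/4,r+3n/4)\qquad\text{for all }r\geq n\geq n_0,\]
for some $n_0\geq8$. The bound $\E\#V_r\leq Cr^m$ controls $f$ for $2\leq n\leq n_0$. Hence $f$ is bounded, and \eqref{eq_recursion} gives \eqref{eq_light}.

Add \eqref{eq_heavy} and \eqref{eq_light}, and let $\varepsilon\downarrow0$ and then $t\uparrow T$. This gives the upper bound in \eqref{eq_count}. For the lower bound, use \eqref{eq_heavy} at a rescaled level $t>T$. By \eqref{eq_edge}, the vertices that do not reach $r+nT$ have expected total mass $o(1)$ at that level. They contribute $o(1)$ to \eqref{eq_heavy}. Let $\varepsilon\downarrow0$ and $t\downarrow T$.
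\end{proof}

We next control all the paths of a sub-tree at once.

\begin{Lemma}
\label{lem_holder}
Let $p\geq16$ and $L\geq1$. Outside a set of $v\in V_r$ of mean cardinality at most $CL^{-p}/\theta+Cr^me^{-c\sqrt n}$, the path from every $x\in T_v$ with $\|x\|\leq r+Tn$ satisfies
\[r\|\hat X(u)-\hat x\|\leq CLn^{1/4}\big(\|x\|-u+\sqrt n\big)^{1/4}\qquad\text{for all }u\in[r,\|x\|].\]
\end{Lemma}

\begin{proof}
Let $\ell_j\coloneqq2^{-j}n$, for those $j\geq4$ with $\ell_j\geq\sqrt n$. For each $u\in r+\ell_j\mathbb Z$ in $[r,r+Tn]$, apply Lemma~\ref{lem_transfer} with $\ell=\ell_j$. Let $\mathcal P$ say that the direction of the path moves by more than $L(n\ell_j)^{1/4}/r$ between levels $u$ and $u-4\ell_j$. Proposition~\ref{prop_single}(b) gives $\beta\leq CL^{-p}2^{-jp/4}$, and Proposition~\ref{prop_count} gives $\E\chi(u+\ell_j/2,u+\ell_j)\leq C2^j/\theta$. There are $O(2^j)$ levels $u$. The sum of these bounds over $u$ and $j$ has the stated size.

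Likewise, consider the vertices in the shell whose direction moves by more than $Ln^{3/8}/r$ while the level first drops by $4\sqrt n$. Their mean number is at most $Cnr^m(Ln^{1/8})^{-p}\leq CL^{-p}/\theta$.

Each exceptional vertex of either kind belongs to one sub-tree $T_v$ with $v\in V_r$, which we discard. For $x$ in any other sub-tree, the motion over $[\|x\|-4\ell_j,\|x\|-2\ell_j]\cap[r,\infty)$ is controlled at scale $j$. Sum over $j$, and use the scale $j=4$ repeatedly below $\|x\|-n/4$.
\end{proof}

\subsection{Convergence between two levels}

For $v\in V_r$, let $\tr_{v,T}$ consist of $v$ and the vertices of $T_v$ with level at most $r+Tn$. Give a vertex of rescaled level $t$ the height $h(t)$ and the label $r(\hat x-\hat v)/(\sigma\sqrt n)$, rotated as in the introduction. Under $\Ito$, let $\tr_T$ be the Brownian tree cut at height $h(T)$, with labels of clock $g\circ h^{-1}$. Neither tree has marks.

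\begin{Proposition}
\label{prop_cut}
For $0<a<T$ and bounded Lipschitz $F$,
\[\frac\theta2\sum_{\substack{v\in V_r\\ v\textnormal{ reaches }r+na}}F(\tr_{v,T})\to\Ito\big[F(\tr_T);\ \textnormal{height}>h(a)\big]\qquad\text{in }L^1.\]
\end{Proposition}

\begin{proof}
By \eqref{eq_edge}, we may discard the sub-trees with an edge longer than $n^{1/4}$ that ends at a level at most $r+Tn$. Their mean number is $o(1/\theta)$.

\textbf{Step 1.} We first sample finitely many paths. Let $\nu_v$ be the measure $(2/\theta)\,dh(t)\,d\zeta$ on $(0,T]\times\mathbb S^m$, with $d\zeta$ normalized, restricted to the pairs such that the path from $(r+nt)\zeta$ passes through $v$. Let $\Phi\geq0$ be a bounded continuous function of the configuration of $k$ paths. Theorem~\ref{thm_key} and dominated convergence give
\begin{equation}
\label{eq_moments}
\E\Big[\frac\theta2\sum_{v\in V_r}\int\Phi\,d\nu_v^{\otimes k}\Big]\to2^{k-1}\int_{(0,T]^k}Q_{t_1,\dots,t_k}(\Phi)\,dh(t_1)\cdots dh(t_k).
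\end{equation}
The second moment of this sum involves two families of $k$ paths. When they do not touch, Lemma~\ref{lem_factor} bounds their contribution by the square of the mean. When they touch, all $2k$ paths are connected, and Theorem~\ref{thm_key}(i) bounds the contribution by $C\theta$. So the sum converges in $L^2$.

Let $\nu$ be the image on the Brownian tree of half the Lebesgue measure on the excursion interval, restricted to heights at most $h(T)$. In our normalization, \cite[Theorem III.4]{LeGall} states that, under $\Ito$ and the $k$-th power of the unrestricted measure, the tree spanned by $k$ points has the following law: for each labeled unordered binary shape, it is $2^{k-1}$ times Lebesgue measure on the edge lengths. The right side of \eqref{eq_moments} is therefore $\Ito[\int\Phi\,d\nu^{\otimes k}]$, with labels placed in $\xi^\perp$ for a uniform $\xi$.

Adding $j$ points that $\Phi$ ignores inserts the $j$-th power of the total mass $|\nu_v|$. The limiting moments are at most $C^{j+k}(j+k)!$, so they determine a measure. We may thus insert any bounded continuous function of the total mass, and retain convergence in probability. Take the function $x^{-k}\psi(x)$, where $\psi$ is continuous with compact support in $(0,\infty)$. This shows that, with weight $\psi(|\nu_v|)$, the labeled tree spanned by $k$ independent samples from $\nu_v/|\nu_v|$ converges to its Brownian counterpart.

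\textbf{Step 2.} We show that the sampled tree is close to the whole tree. Fix $\delta<a$. For $j\geq0$ with $(j+1)\delta\leq T$, call $v'\in V_{r+j\delta n}$ \emph{essential} if it reaches $r+(j+1)\delta n$. Apply \eqref{eq_light} with base level $r+j\delta n$, and integrate over the middle third of this interval of levels. It follows that the mean number of essential vertices through which the paths have $\nu_v$-measure less than $\varepsilon$ is at most $(C_\delta\varepsilon^2+o(1))/\theta$. Also, the mean number of $v$ with $|\nu_v|>1/\varepsilon$ is at most $C\varepsilon/\theta$.

In any other sub-tree, there are at most $T/(\delta\varepsilon^2)$ essential vertices. Each is missed by the $k$ sampled paths with probability at most $(1-\varepsilon^2)^k$. When none is missed, every vertex of $\tr_{v,T}$ has an ancestor in the sampled tree within distance $2\delta$. By Lemma~\ref{lem_holder}, their labels differ by at most $CL\delta^{1/4}$, except in a set of sub-trees of mean cardinality $(CL^{-p}+o(1))/\theta$. The total error is arbitrarily small if we choose $L$, $\delta$, $\varepsilon$ and $k$ in this order. The same approximation holds for $\tr_T$, since $\nu$ has full support and the labels are continuous.

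We have proved convergence in probability with the weight $\psi(|\nu_v|)$. The event $\{\text{height}>h(a)\}$ is a continuity set for the limit, and on it the bounds of Step 2 allow us to remove the weight. Finally, for $F=1$ the means converge by \eqref{eq_count}. This gives uniform integrability, and hence convergence in $L^1$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Take $n=r$. Then $h(\infty)=1/(d-2)$ and $N_r=2/(\theta h(\infty))$. A point of rescaled level $t$ has $\hgt=(d-2)h(t)$ and $g(t)=q(\hgt)$.

\textbf{Step 1.} We count the infinite sub-trees. The quantity $\E\sum_vM_v(R)M_v(R')$ is the probability that two uniform paths from levels $R$ and $R'$ coalesce above $r$. By Theorem~\ref{thm_key}(iii), uniformly in $R\geq Tr$,
\[\E\sum_{v\in V_r}\big(M_v(R)-M_v(Tr)\big)^2\leq\theta\,(C/T+o(1)).\]
If $T_v$ is finite, then $M_v(R)=0$ for large $R$. Indeed, almost surely $B(0,R)$ contains no empty ball of radius $R/4$ for large $R$. By Fatou's lemma, the mean number of $v$ with $T_v$ finite and $M_v(Tr)>\varepsilon\theta$ is at most $(C/T+o(1))/(\varepsilon^2\theta)$. Subtract this from \eqref{eq_heavy}, and let $T\to\infty$ and then $\varepsilon\to0$. Together with $\chi_r\leq\chi(r,Tr)$ and \eqref{eq_count}, this gives
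\begin{equation}
\label{eq_infinite}
\E\chi_r\sim N_r\qquad\text{and}\qquad\lim_{T\to\infty}\limsup_{r\to\infty}\ \theta\,\E[\chi(r,Tr)-\chi_r]=0.
\end{equation}

\textbf{Step 2.} We remove the cut. For $i\geq i_0$, apply Lemma~\ref{lem_holder} with both $n$ and $r$ replaced by $r_i\coloneqq2^ir$, with $T=1$, $L=2^{i/4}$ and $p$ large. Since $1/\theta(r_i,r_i)\leq C2^{im}/\theta$, the mean total number of exceptional sub-trees is at most $(C2^{-i_0}+o(1))/\theta$. In all other sub-trees, labels move by at most $C2^{-i/4}$ along any path between levels $r_{i+1}$ and $r_i$. Hence they move by at most $C2^{-i_0/4}$ above $r_{i_0}$.

Ignoring marks, $\tr_v$ is thus close to the tree cut at $r_{i_0}$ when $i_0$ is large. Proposition~\ref{prop_cut}, \eqref{eq_infinite} and the scaling invariance of the Brownian tree now prove the theorem for unmarked trees.

\textbf{Step 3.} We restore the marks. Fix $a<1$ and mark all points of height at least $a$. This operation is continuous at almost every limiting tree, because the height function almost surely has no local maximum equal to $a$. As $a\uparrow1$, these marked sets converge to $\{\hgt=1\}$ in the limiting tree, by compactness.

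For the RST, fix $i_0$ and apply \eqref{eq_infinite} at level $r_{i_0}$. When $a$ is close to $1$, outside an arbitrarily small proportion of the sub-trees, every vertex of $V_{r_{i_0}}$ with a descendant of height at least $a$ has an infinite sub-tree. Degrees are finite, so this vertex lies on an infinite branch. By Step 2, every point of height at least $a$ is then within $C2^{-i_0/4}$ of an infinite branch, in distance and in label. Let $a\uparrow1$ and then $i_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_dsf}]
Fix $n$ and $T>1$, take $h(t)=g(t)=t$, and let $r\to\infty$. By Lemma~\ref{lem_perco} and the Mecke equation, for $u\geq Cn$ the mean number of $v\in V_r$ whose cut sub-tree has Euclidean diameter larger than $u$ is at most $Cnr^me^{-cu}$. The same bound holds per unit area in the DSF. So cut sub-trees are finite, and are determined in a bounded window up to an arbitrarily small error.

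By the Mecke equation, isotropy and the local convergence described in Section~\ref{sec_single},
\[\frac1{|\mathbb S^m|r^m}\,\E\sum_{v\in V_r,\ v\text{ reaches }r+n}F(\tr_{v,T})\]
therefore converges to the expected sum over $V^{(n)}$ for the DSF sub-trees cut at depth $Tn$. Choose $r=r(n)$ growing fast enough, and apply Proposition~\ref{prop_cut} with $\lambda=0$ and $a=1$. This gives $\E\#V^{(n)}\sim2/(|\mathbb S^m|r^m\theta)$, which is the stated formula, and the convergence of the cut trees. Since $\E\#V^{(n)}\to0$, stationarity shows that all sub-trees are finite. Finally, $\E\#V^{(Tn)}/\E\#V^{(n)}\to1/T$, so letting $T\to\infty$ removes the cut.
\end{proof}

\section{Coalescence of two paths}
\label{sec_two}

The goal of this section is the following estimate, whose proof also defines $\gamma$.

\begin{Proposition}
\label{prop_two}
Start two paths in independent uniform directions at levels in $[r,r+Tn]$, the lower level being $r+nt$. The following hold uniformly in these levels.
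\begin{itemize}
\item[\textnormal{(a)}] For large $n$, they touch above $r$ with probability at most $C\theta$.
\item[\textnormal{(b)}] For fixed $\delta>0$, the probability that they coalesce at a level $u>r$ and touch above $u+\delta n$ is $o(\theta)$.
\item[\textnormal{(c)}] For $0\leq a\leq t$, they coalesce above $r+na$ with probability $\theta\,(h(t)-h(a)+o(1))$.
\end{itemize}
The same holds under $\P_{z,z'}$, for independent uniform $z,z'$ at a level $r+nt\in\mathbb G$, after discarding the pairs with $\|z-z'\|\leq6\kappa$.
\end{Proposition}

\subsection{Two Markov chains}

From two points $z,z'$ at a level of $\mathbb G$ we define two chains $(s_i,z_i,z_i')$. The \emph{free chain} follows the common renewals of two paths under $\P_z\otimes\P_{z'}$. The \emph{interacting chain} follows the separated renewals under $\P_{z,z'}$. It \emph{dies} when there is no further one, and the depth of its last step is then measured down to the coalescence level. For both chains, depths and displacements have uniformly exponential tails, by Lemmas~\ref{lem_perco} and~\ref{lem_renewal}. Set
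\[Z_i\coloneqq r\|\hat z_i-\hat z_i'\|.\]
Unless stated otherwise, we consider only the $O(n)$ steps starting at a level in $[r-n/2,r+Tn]$.

Define the sizes and pieces of the two paths up to their next common renewal as in Section~\ref{sec_single}, and let $D$ be the larger size. Call the step \emph{close} if $\|z-z'\|\leq4D$. If a step is not close, its two pieces are disjoint and the renewal is separated. Lemma~\ref{lem_factor} therefore couples the two chains up to the start of their first close step, whose index we denote by $\iota$. A death can only occur in a close step, and for either chain
\begin{equation}
\label{eq_close}
\P(\text{step $i$ is close}\mid s_i,z_i,z_i')\leq Ce^{-cZ_i}.
\end{equation}
We use three further facts.

\begin{itemize}
\item[(F1)] \emph{The paths do not touch above $s_\iota+\kappa$.} Pieces of steps whose indices differ by at least two lie in disjoint shells. Suppose that two consecutive steps, of sizes $D$ and $D_1$, are not close. The distance from $z_1$ to $z'$ exceeds both $3D$ and $4D_1-D$, and hence exceeds $D+D_1$. The corresponding pieces are disjoint.
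\item[(F2)] \emph{From $Z\leq K$, the interacting paths coalesce within depth $1$ with probability at least $c(K)>0$.} It suffices that $B^0(z,2\|z-z'\|+10)$ contains only the two points prescribed by $E(z)$ and $E(z')$. The higher point is then joined to the lower one.
\item[(F3)] \emph{If the free chain starts in independent uniform directions, then $\hat z_i$ and $\hat z_i'$ are independent and uniform given the sequence of levels.} Rotating the two environments separately does not change the levels.
\end{itemize}

Let $\mu_2$ be the mean depth of a free step in the flat limit. Formula \eqref{eq_iso} holds for each path over such a step, with two vectors $U,U'$ that are independent given the angles and the depth. For each path, the next common renewal is a stopping time given the other path. Wald's identities in the flat limit thus give
\begin{equation}
\label{eq_v}
v(s)\coloneqq\frac{r^2}m\E\sin^2\alpha=(\sigma^2\mu_2+o(1))\frac{r^2}{s^2}.
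\end{equation}
Write $\Delta\varphi(Z)\coloneqq\varphi''(Z)+(m-1)\varphi'(Z)/Z$.

\begin{Lemma}
\label{lem_drift}
Let $\varphi$ be $C$-Lipschitz and $\Lambda\geq\max(Z_0,1)$. Suppose that the derivatives of order $j=1,2,3$ of $y\mapsto\varphi(\|y\|)$ are bounded by $K\Lambda^{-j}$ when $|\|y\|-Z_0|\leq\Lambda/2$. Then, for the free chain,
\[\E\varphi(Z_1)-\varphi(Z_0)=v(s_0)\Delta\varphi(Z_0)+O(K\Lambda^{-3}+Kr^{-2}+e^{-c\Lambda}).\]
\end{Lemma}

\begin{proof}
Let $y\coloneqq r(\hat z-\hat z')$. By \eqref{eq_iso}, its increment has exponential tails and mean $-\E[1-\cos\alpha]\,y=O(Z_0/r^2)$. Its matrix of second moments is $v(s_0)(P+P')+O(r^{-2})$, where $P$ and $P'$ are the projections on $z^\perp$ and $z'^\perp$. We also have $|\hat y\cdot\hat z|=|\hat y\cdot\hat z'|=Z_0/(2r)$. Apply Taylor's formula on the event that the increment is at most $\Lambda/2$. The first-order term is $O(Kr^{-2})$, the second-order term is $v(s_0)\Delta\varphi(Z_0)+O(Kr^{-2})$, and the remainder is $O(K\Lambda^{-3})$. The complementary event is handled by the exponential tails.
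\end{proof}

\subsection{Dimensions $d\geq4$}

\begin{Lemma}
\label{lem_transient}
Let $d\geq4$. For either chain and any initial state, the mean number of close steps of index at least $j$ is at most $C(1+j)^{-1/5}$.
\end{Lemma}

\begin{proof}
Let $\varphi(Z)\coloneqq(L^2+Z^2)^{-1/4}$, with $L$ a large constant, and set $\varphi=0$ after death. Since $m\geq3$, we have $\Delta\varphi\leq-\varphi^5/4$. Lemma~\ref{lem_drift}, with $\Lambda^2=L^2+Z_0^2$ and $K=C\Lambda^{-1/2}$, gives for the free chain
\begin{equation}
\label{eq_super}
\E\varphi(Z_1)\leq\varphi(Z_0)-c\varphi(Z_0)^5+Cr^{-2},
\end{equation}
with $c$ independent of $L$.

We check \eqref{eq_super} for the interacting chain. We have $0\leq\varphi(0)-\varphi(Z)\leq L^{-5/2}Z^2$. By the coupling and \eqref{eq_close}, its drift exceeds that of the free chain by at most $CL^{-5/2}e^{-cZ_0}$. This is absorbed in \eqref{eq_super} for $Z_0\geq K_0$, with $K_0$ independent of $L$. For $Z_0\leq K_0$, (F2) gives $\E\varphi(Z_1)\leq(1-c(K_0))\varphi(0)$, which implies \eqref{eq_super} once $L$ is large.

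Let $u_i$ and $u_i'$ be the expectations of $\varphi(Z_i)$ and $\varphi(Z_i)^5$ on the event that step $i$ is among the steps considered. There are $O(r)$ such steps, so \eqref{eq_super} gives $\sum_{i\geq j}u_i'\leq C(u_l+1/r)$ for every $l\leq j$. Since $u_i^5\leq u_i'$, the case $j=0$ shows that $\min_{l\leq j}u_l\leq C(1+j)^{-1/5}$. We may assume $j\leq Cr$, and we conclude by \eqref{eq_close}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_two} under $\P_{z,z'}$, for $d\geq4$]
Let $A$ be an event determined by the free levels $s_0,\dots,s_i$, and let $B$ concern the interacting chain from step $i$ on. By (F3), \eqref{eq_close} and the Cauchy--Schwarz inequality,
\begin{equation}
\label{e_entry}
\P(A,\ \iota=i,\ B)\leq Cr^{-m}\,\P(A)\sup_{z,z'}\P_{z,z'}(B)^{1/2}.
\end{equation}
The same holds for the free chain, with ``step $i$ is close'' in place of $\iota=i$. In particular, a close step occurs with probability at most $Cnr^{-m}$. By Lemma~\ref{lem_transient}, a death more than $\ell$ steps after $\iota$ has probability at most $C\ell^{-1/10}nr^{-m}$. For fixed $\ell$, the probability that steps $\iota,\dots,\iota+\ell$ have total depth larger than $\sqrt n$ is $o(nr^{-m})$. With (F1), this proves (a) and (b), once we know that $\gamma>0$.

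For (c), put $u\coloneqq r+na$. Group the steps into blocks of a fixed large number $b$ of steps, and let $\ell\coloneqq\lceil\sqrt b\rceil$. Let $p_b(s)$ be the probability that the interacting chain, started uniformly at level $s$, dies within $b$ steps. From $(z,z')$, a close step occurs within $b$ steps with probability at most $C_be^{-c\|z-z'\|/b}$. The flat limit and dominated convergence show that $s^mp_b(s)$ has a limit $\beta_b$ as $s\to\infty$.

Let $P_b$ be the probability that step $\iota$ and the death lie in the same block, and that this block starts above $u$. The probability of coalescing above $u$ differs from $P_b$ through three events:
\begin{itemize}
\item the death occurs more than $\ell$ steps after $\iota$, which we have already bounded;
\item $\iota$ is among the last $\ell$ indices of a block, which has probability at most $C(n/b+1)\ell r^{-m}$;
\item the block starts above $u$ but the coalescence is at a level at most $u$, which has probability at most $C_br^{-m}$, by summing exponential tails over the level at which the block starts.
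\end{itemize}
By the coupling and the Markov property, with the expectation taken for the free chain,
\[P_b=\sum_{j\geq0}\E\Big[\P_{z_{jb},z'_{jb}}(\text{death within $b$ steps});\ s_{jb}>u,\ \iota\geq jb\Big].\]
We remove the condition $\iota\geq jb$. The cost is at most the mean number of blocks of the free chain that start above $u$, contain a close step, and are preceded by one. The first close step of such a block is either among its first $\ell$ steps, or comes at least $\ell$ steps after the previous close step. By \eqref{e_entry} and Lemma~\ref{lem_transient}, the cost is at most $C(\ell/b+\ell^{-1/10})nr^{-m}+C_br^{-m}$.

Without that condition, (F3) turns the sum into $\E\sum_jp_b(s_{jb})\mathbf 1_{s_{jb}>u}$. The law of large numbers for the depths yields
\[\P(\text{coalescence above }u)=\frac{\beta_b}{b\mu_2}\int_u^{s_0}\frac{d\rho}{\rho^m}+\big(O(b^{-1/20})+o(1)\big)nr^{-m}.\]
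The left side does not depend on $b$. Hence $\beta_b/(b\mu_2)$ is a Cauchy sequence. We define $\gamma$ as its limit, and (c) follows.

It remains to prove $\gamma>0$. Start near level $r+n$. The mean number of free states above $r+1$ with $Z_i\leq1$ is at least $cnr^{-m}$, by (F3). The steps from such states are close. By Lemma~\ref{lem_transient}, their mean number given that there is one is bounded. So $\P(s_\iota>r+1)\geq cnr^{-m}$. By (F3) and \eqref{eq_close}, the part of this event where $Z_\iota>K$ has probability at most $Ce^{-cK}nr^{-m}$. For a large fixed $K$, the interacting chain therefore visits $\{Z\leq K\}$ above $r+1$ with probability at least $cnr^{-m}$. Now apply (F2).
\end{proof}

\subsection{Dimension $d=3$}

\begin{Lemma}
\label{lem_recurrent}
Let $d=3$. Uniformly over $s_0\in[r-\kappa,r+Tn]$ and $Z_0\leq\log^2n$, the interacting paths coalesce within depth $n^{4/5}$ with probability $1-o(1)$.
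\end{Lemma}

\begin{proof}
Let $f(Z)\coloneqq\sqrt{\log\max(Z,e)}$, with $f=0$ after death. By Lemma~\ref{lem_drift} and \eqref{eq_close}, the drift of $f$ is at most $-cZ^{-2}(\log Z)^{-3/2}\leq-n^{-7/10}$ for $K_0\leq Z\leq n^{1/3}$ and $n$ large. For $Z\leq K_0$ the drift is bounded above, and by (F2) the mean number of visits to this set is bounded.

Let $J$ be the first index at which the chain has died, or $Z>n^{1/3}$, or the level is below $r-n/2$. Optional stopping gives
\[\E f(Z_J)+n^{-7/10}\,\E J\leq f(Z_0)+C=O\big(\sqrt{\log\log n}\big).\]
With probability $1-o(1)$, the chain therefore does not exceed $n^{1/3}$, and $J\leq n^{3/4}$. With probability $1-o(1)$, these steps have total depth at most $n^{4/5}$, so the chain has died.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_two} under $\P_{z,z'}$, for $d=3$]
For the free chain, let $\tau$ be the first index with $Z_\tau\leq\log^2n$. For $u\in[r-\kappa,s_0]$, let $J$ be the first index with $s_J<u$. We claim that
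\begin{equation}
\label{eq_hit}
p\coloneqq\P(\tau<J)=\frac{\sigma^2}{\log n}\int_u^{s_0}\frac{d\rho}{\rho^2}+o(\theta).
\end{equation}
This suffices. Indeed, by (F3) and \eqref{eq_close}, a close step precedes $\tau$ with probability at most $Cnr^{-2}e^{-c\log^2n}=o(\theta)$. Parts (a), (b) and (c) then follow from \eqref{eq_hit}, (F1) and Lemma~\ref{lem_recurrent}.

Let $\psi\geq0$ be smooth on $(0,\infty)$, equal to $\log(1/x)$ on $(0,1/2]$ and to $0$ on $[1,\infty)$. Then $\Delta\psi$ is bounded and $\int_0^\infty x\Delta\psi(x)\,dx=1$. Put $\varphi(Z)\coloneqq\psi(\max(Z,1)/\sqrt n)$. For $Z>\log^2n$, Lemma~\ref{lem_drift} shows that the drift of $\varphi$ is
\[v(s)\,n^{-1}(\Delta\psi)(Z/\sqrt n)+O(Z^{-3}).\]
By (F3), given the levels, each $Z_i$ has density $Z/(2r^2)$ on $[0,2r]$. Sum the drifts over $i<\tau\wedge J$. The error terms contribute $O(nr^{-2}/\log^2n)$. Extending the sum of the main terms to all $i<J$ costs $O(p)$. Using \eqref{eq_v}, we obtain
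\[\E\varphi(Z_{\tau\wedge J})-\E\varphi(Z_0)=\frac{\sigma^2}2\int_u^{s_0}\frac{d\rho}{\rho^2}+O(p)+o(nr^{-2}).\]
Since $Z_J$ has the law of $Z_0$, the left side equals $\E[\varphi(Z_\tau)-\varphi(Z_J);\tau<J]$. Now $\varphi(Z_\tau)=\frac12\log n+O(\log\log n)$, while
\[\E[\varphi(Z_J);\tau<J]\leq p\log\log n+\E[\varphi(Z_J);\varphi(Z_J)>\log\log n]=p\log\log n+o(nr^{-2}).\]
This proves \eqref{eq_hit}.
\end{proof}

\subsection{General starting levels}

\begin{proof}[End of the proof of Proposition \ref{prop_two}]
Let $R\coloneqq r+nt$. By Lemma~\ref{lem_perco}, the set $H^+_{R-\sqrt n}$ of the lower path meets $O(\sqrt n)$ unit cubes on average, and it reaches level $R/2$ with probability at most $Ce^{-cR}$. By Lemma~\ref{lem_factor} and Proposition~\ref{prop_single}(c), the two paths touch above $R-\sqrt n$ with probability $O(\sqrt nR^{-m})=o(\theta)$. This settles the case $R-\sqrt n\leq r$.

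Otherwise, restart at the first common renewal $s$ below $R$. By Lemmas~\ref{lem_renewal} and~\ref{lem_negligible}, the paths touch above $r$ without such a renewal above $R-\sqrt n/2$ with probability $o(\theta)$. By Lemma~\ref{lem_factor}, up to a further error $o(\theta)$, the restart points have the law they have for independent paths. Given $s$, their directions are then independent and uniform. Apply the case already proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_key}\textnormal{(iii)}]
Let $R$ be the lower starting level. Perform the same restart, with $\sqrt R$ in place of $\sqrt n$. The error is $O(\sqrt R\,R^{-m}+e^{-c\sqrt R})=o(\theta)$. We have shown that the free chain with uniform directions has a close step in $[\rho,2\rho]$ with probability at most $C\theta(\rho,\rho)$. Summing over dyadic shells, it has one above $Tr/2$ with probability at most $C\theta/T$.

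Outside that event, the two chains agree up to their first state below $Tr/2$. Its level is within $\sqrt r$ of $Tr/2$, except with probability $o(\theta)$. By (F3) and Proposition~\ref{prop_two}(c), the probability of coalescing above $r$ is $\theta\,(h(T/2-1)+O(1/T)+o(1))$. Finally, $h(T/2-1)=h(\infty)+O(1/T)$.
\end{proof}

\section{Proof of Theorem \ref{thm_key}}
\label{sec_key}

\subsection{Upper bound}

For $S\subset\{1,\dots,k\}$, let $\K_S$ be the event that the paths indexed by $S$ are connected by touching above $r$. The next lemma contains part (i). It also shows that an event which is negligible for a few of the paths remains negligible when the others are added.

\begin{Lemma}
\label{lem_domination}
For large $n$, we have $\P(\K)\leq C\theta^{k-1}$. If $\#S=j\geq1$ and $B\subset\K_S$ is determined by the record at level $r$ of the paths indexed by $S$, then
\[\frac{\P(B\cap\K)}{\theta^{k-1}}\leq C\Big(\frac{\P(B)}{\theta^{j-1}}\Big)^{2^{j-k}}.\]
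\end{Lemma}

\begin{proof}
Let $X'_1,\dots,X_k'$ be copies of the paths built on independent environments, and set
\[W_i\coloneqq\theta^{-1}\sum_l\P(X_l'\text{ touches }X_i\text{ above }r\mid X_i).\]
We first show that all moments of $W_i$ are bounded. Let $A_a$ be the same quantity, computed with only the first $a$ pieces of $X_i$. This is an increasing process, adapted to the renewals of $X_i$. By the Markov property, Proposition~\ref{prop_two}(a) and Proposition~\ref{prop_single}(c), the conditional mean of $A_\infty-A_a$ given the first $a$ steps is at most $C$. By Proposition~\ref{prop_single}(c), a piece of size $D$ causes a jump of at most $CD^d(\log n)/n$. As there are $O(n)$ pieces, the largest jump $A^*$ has bounded moments. The Garsia--Neveu inequality \cite[Chapter VI]{DM} states that $\|A_\infty\|_p\leq p\|\Xi\|_p$ whenever $\E[A_\infty-A_{a-1}\mid\mathcal F_a]\leq\E[\Xi\mid\mathcal F_a]$ for all $a$. It applies with $\Xi=C+A^*$.

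By Lemma~\ref{lem_factor}, given the record of the paths in $S$, another path touches them with probability at most $\theta\sum_{i\in S}W_i$. We deduce by induction on $\#S$ that, for all $p\geq0$ and $i\in S$,
\begin{equation}
\label{eq_W}
\E[W_i^p;\K_S]\leq C\theta^{\#S-1}.
\end{equation}
Indeed, a connected graph with at least two vertices has a vertex $l\neq i$ whose removal leaves it connected. Condition on the other paths, and use $W_i^pW_{i'}\leq W_i^{p+1}+W_{i'}^{p+1}$. The case $p=0$ of \eqref{eq_W} is the first claim.

On $B\cap\K$, the remaining paths can be added to $S$ one at a time while preserving connectedness. By \eqref{eq_W} and the Cauchy--Schwarz inequality,
\[\P(B,\ X_l\text{ touches a path of }S)\leq\theta\sum_{i\in S}\E[W_i;B]\leq C\theta^j\big(\P(B)/\theta^{j-1}\big)^{1/2}.\]
Iterate, and sum over the possible orders.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm_key}\textnormal{(ii)}]
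We argue by induction on $k$, cutting the tree at its lowest branch point. The case $k=1$ is Proposition~\ref{prop_single}(a). Fix a small $\delta>0$, and write $\rho_a\coloneqq r+a\delta n$ for real $a$. We call a quantity \emph{negligible} if, after division by $\theta^{k-1}$, it tends to $0$ as $n\to\infty$ and then $\delta\to0$.

\textbf{Step 1.} We show that the following events are negligible on $\Co$.
\begin{enumerate}
\item Some $b_{ii'}$ with $i\neq i'$ is within $5\delta$ of $0$ or of one of $t_1,\dots,t_k$.
\item Two paths touch more than $\delta n/2$ above their coalescence level.
\item A path has an edge longer than $n^{1/4}$. Or two or three paths, before any touching between them, cross an interval of levels of length $\sqrt n$ with no common renewal.
\item Three paths have all their pairwise coalescence levels in one interval $[\rho_j,\rho_{j+3}]$, with $j$ an integer.
\end{enumerate}
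For the first two events, use Proposition~\ref{prop_two}(c) and (b), and Lemma~\ref{lem_domination}. For the third, use Lemmas~\ref{lem_factor}, \ref{lem_renewal} and~\ref{lem_negligible}.

For the fourth, consider three paths for which the other events fail. They have a common renewal within $\sqrt n$ below $\rho_{j+4}$, and they have not yet touched. By Lemma~\ref{lem_factor}, the law of their restart points is dominated by the law for independent paths, under which the directions are independent and uniform. Apply the first claim of Lemma~\ref{lem_domination} with $(4\delta n,\rho_j)$ in place of $(n,r)$. The probability is at most $C(\delta\theta)^2$, with $C$ independent of $\delta$. The sum over $j$ is at most $C\delta\theta^2$. The second claim of that lemma adds the remaining paths.

\textbf{Step 2.} We factorize. Outside these events, there are a unique integer $j$ and a unique partition $\{A,B\}$ of the paths such that each of $A$ and $B$ has merged into one path above $\rho_{j+3}$, and these two paths coalesce in $(\rho_j,\rho_{j+1}]$.

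Fix $j\geq1$ with $(j+4)\delta<\min_it_i$, and fix $\{A,B\}$. Let $s$ be the first common renewal of the two merged paths below $\rho_{j+2}$, with restart points $z,z'$. Let $\mathcal U$ be the event that both families have merged above $\rho_{j+3}$, that $s\geq\rho_{j+2}-\sqrt n$, and that their edges starting above $s+\kappa$ have length at most $n^{1/4}$.

Define a measure $\Pi$ as follows. Build $A$ and $B$ on independent environments, and restrict to $\mathcal U$. Continue from $z,z'$ under $\P_{z,z'}$, discarding $\|z-z'\|\leq6\kappa$, and restrict to coalescence in $(\rho_j,\rho_{j+1}]$. By Lemma~\ref{lem_factor} and the Markov property, the true law, restricted in the same way, agrees with $\Pi$ on the event that $A$ and $B$ do not touch above $s+\kappa$. It remains to find the limit of $\theta^{1-k}\Pi$, and to show that touching has $\Pi$-measure $o(\theta^{k-1})$.

We will use the following observation. For independent families, $\mathcal U$ has probability $O(\theta^{k-2})$. By Lemma~\ref{lem_negligible}, up to an error $o(\theta^{k-2})$, each family renews between $\rho_{j+5/2}$ and $\rho_{j+11/4}$. From then on, it is a single path with a uniform direction, and is no longer biased by its mergers. In particular, $\rho_{j+2}-s$ is tight after normalization by $\theta^{k-2}$.

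\textbf{Step 3.} We compute the limit. Let $O$ be uniform among the orthogonal maps sending $e_d$ to $\hat z$. Let $Y_A$ be the configuration of $A$ above $s$, with labels measured from $\hat z$ and rotated by $O^{-1}$. Define $O'$ and $Y_B$ in the same way. Rotating the two families separately changes neither $\mathcal U$ nor $s$. Hence, before we continue the paths, $O$ and $O'$ are independent Haar matrices, independent of $(Y_A,Y_B,s)$. The continuation depends only on $(s,Oe_d,O'e_d)$.

By the induction hypothesis, $\theta^{2-k}$ times the law of $(Y_A,Y_B)$ on $\mathcal U$ converges to a product measure. Each factor is defined as $Q$ is, with its root at level $(j+2)\delta$, labels in $e_d^\perp$, and no branch point below $(j+3)\delta$.

For fixed $s$, let $\mathcal L_s$ be $\theta^{-1}$ times the law of $O$, $O'$ and the continuation, restricted to coalescence in $(\rho_j,\rho_{j+1}]$. The following hold uniformly in $s$.
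\begin{itemize}
\item The mass of $\mathcal L_s$ tends to $h((j+1)\delta)-h(j\delta)$, by Proposition~\ref{prop_two}(c).
\item For large $n$, the event that a label moves by more than $y$ between levels $s$ and $\rho_j$ has $\mathcal L_s$-mass at most $C\delta(\delta/y^2)^{1/2}$. This follows from Proposition~\ref{prop_single}(b), and from Lemma~\ref{lem_domination} for two paths with $(2\delta n,\rho_j)$ in place of $(n,r)$.
\item The direction $\xi$ is uniform, and the labels below $\rho_j$ converge to a Brownian motion in $\xi^\perp$ with clock $g$. To see this, restart the merged path at its first renewal below $\rho_j-\sqrt n$, and use Lemma~\ref{lem_negligible} and Proposition~\ref{prop_single}(a).
\end{itemize}
It follows that $\hat z-\xi$ and $\hat z'-\xi$ tend to $0$. Given the continuation, $O$ and $O'$ are still uniform among the maps with the prescribed image of $e_d$. In the limit, the two upper trees and the lower path are therefore independent given $\xi$, and their labels lie in $\xi^\perp$.

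Now erase the motion of the labels between $\rho_j$ and $s$, and move the lowest branch point to $j\delta$. By the second estimate with $y=\delta^{1/4}$, this changes the integral of a bounded Lipschitz function against $\theta^{1-k}\Pi$ by $O(\delta^{5/4})$. The sum of these errors over $j$ is $O(\delta^{1/4})$. The modified measure converges as $n\to\infty$. Its limit consists of the two upper trees attached to a Brownian path on $[0,j\delta]$, with weight $h((j+1)\delta)-h(j\delta)$. Summing over $j$ and $\{A,B\}$ gives a Riemann sum for the decomposition of $Q_{t_1,\dots,t_k}$ at its lowest branch point. It converges to $Q_{t_1,\dots,t_k}$ as $\delta\to0$.

\textbf{Step 4.} We exclude touching under $\Pi$, for fixed $\delta$. Let $0<\eta<1/10$.

First consider touching between lenses of vertices below $\rho_{j+2+2\eta}$. Restart each family at its first renewal below $\rho_{j+2+3\eta}$, and apply Proposition~\ref{prop_two}(a) on a shell of width $4\eta\delta n$. This gives $\Pi$-measure at most $C\eta\theta^{k-1}$ when both restarts occur within $\sqrt n$ of that level. The event that one of them occurs later and the families touch has measure $o(\theta^{k-1})$, by the proof of Lemma~\ref{lem_negligible}.

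Any other touching forces a path of $A$ and a path of $B$ to have labels within $o(1)$ of each other, at rescaled levels that are within $o(1)$ of each other and at least $(j+2+\eta)\delta$. By Step 2, we may restrict $s$ to a bounded number of values. For each value, $\Pi$ is dominated by the product of $\theta\mathcal L_s$ and the law of $(Y_A,Y_B)$ on $\mathcal U$. By the second estimate of Step 3, the difference between the labels of $z$ and $z'$ is tight under $\mathcal L_s$. In any subsequential limit of the normalized product, the difference between the two paths is thus a time-changed Brownian motion in dimension $m\geq2$, with an independent starting point. Almost surely it does not hit $0$ at a positive time. So this kind of touching has measure $o(\theta^{k-1})$.

Letting $\eta\to0$ completes the induction.
\end{proof}

\end{document}
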